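\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathfrak T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bT}{\mathbf T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\FPC}{\mathrm{FPC}}
\newcommand{\FPR}{\mathrm{FPR}}
\newcommand{\monPC}{\textup{mon-PC}}
\newcommand{\LIN}{\mathrm{3LIN}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Tractable Constraint Satisfaction in Rank Logic]{Every Tractable Constraint Satisfaction Problem Is Solved by the Monomial Calculus and Definable in Rank Logic}
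\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that one simple algebraic proof system solves every finite-domain constraint satisfaction problem (CSP) on the tractable side of the Bulatov--Zhuk dichotomy. The system is the \emph{monomial calculus of bounded degree}, run over several prime fields that share the monomials they derive. It makes no use of polymorphisms, and the required degree depends only on the size and the arity of the template.

It follows, without any complexity-theoretic assumption, that a CSP is definable in \emph{rank logic} if, and only if, the core of its template has a weak near-unanimity polymorphism. We determine exactly which characteristics are needed. We also characterise the templates with bounded-degree refutations in the \emph{polynomial calculus} over any field of positive characteristic. Finally, every tractable CSP is solved by \emph{cohomological $k$-consistency} and has polynomial-size refutations in \emph{bounded-depth Frege systems with modular counting gates}. The proof combines a structure theorem of Zhuk with a retraction of constraint systems onto coset constraints over $p$-groups.
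\end{abstract}

\maketitle

\section{Introduction}

A proof system with efficient proof search is an algorithm, and one may ask which problems this algorithm solves. Gr\"adel, Grohe, Pago and Pakusa~\cite{GGPP} discovered that the answer is often a well-known logic. Bounded-width resolution corresponds to existential fixed-point logic, and the bounded-degree monomial calculus over $\mathbb Q$ corresponds to fixed-point logic with counting ($\FPC$). Over finite fields the polynomial calculus can solve linear equations that are out of reach for $\FPC$. For these fields their methods give lower bounds, but they do not tell us how much the calculus can do.

In this paper we answer that question for constraint satisfaction problems. For a finite relational structure $\TT$, the \emph{template}, let $\Hom(\TT)$ be the class of finite structures that have a homomorphism to $\TT$. Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk20} proved that $\Hom(\TT)$ is in polynomial time if $\TT$ is a \emph{Taylor template}, that is, if its core has a weak near-unanimity polymorphism. All other templates give NP-complete problems. We use the word \emph{tractable} for the first case. Both algorithms compute with the polymorphism and make many arbitrary choices, so neither is the proof search of a natural proof system or the evaluation of a formula. Finding a generic and symmetric algorithm that does the same job has since become one of the main goals of the area.

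Two examples show what such an algorithm must be able to do. The first is a system of equations $x+y+z=b$ over $\F_2$. Let us write $[s]$ for the indicator function of a partial assignment $s$, and call it a \emph{monomial}. Each equation is a sum of monomials $[s]$ for assignments $s$ that violate it. So if the system is unsolvable, then the constant $1$ is an $\F_2$-linear combination of violating monomials of degree three. Over a field of another characteristic, polynomial calculus refutations of such systems can require linear degree~\cite{BGIP}.

The second example is due to Lichter and Pago~\cite{LP}. There is a tractable template whose instances can say that a given system modulo $2$ \emph{or} a given system modulo $3$ is solvable. No single field refutes these instances in bounded degree, and they also fool several hierarchies that solve linear equations over $\Z$. However, linear algebra over $\F_2$ excludes the first alternative, and linear algebra over $\F_3$ excludes the second. The two conclusions are monomials, so they make sense in every field, and together they are contradictory.

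This suggests a proof system $\monPC_k[\Pi]$, for a number $k$ and a set $\Pi$ of primes. It maintains a set of \emph{excluded} partial assignments with at most $k$ variables. It starts with those that violate a constraint, and it keeps the set closed under extensions. It excludes $s$ whenever $[s]$ is an $\F_p$-linear combination of excluded monomials for some $p\in\Pi$. The instance is refuted when the empty assignment is excluded. For a single prime this is the monomial calculus of Berkholz and Grohe~\cite{BG}. Is this elementary kind of reasoning enough for \emph{all} tractable templates?

We show that it is. With every template we associate a set $\Pi(\TT)$ of primes, which records the characteristics of the linear equations that $\TT$ can simulate. If $\TT$ is a Taylor template, this set contains only primes up to $|T|$. Otherwise it contains all primes. Let $\FPR_\Pi$ be fixed-point logic with rank operators over the fields $\F_p$, $p\in\Pi$. Our main result is that, for every template $\TT$ and every finite non-empty set $\Pi$ of primes,
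\[
\Pi(\TT)\subseteq\Pi
\iff \text{some }\monPC_k[\Pi]\text{ decides }\Hom(\TT)
\iff \Hom(\TT)\text{ is definable in }\FPR_\Pi .
\]

\medskip
The article is structured as follows. In Section~\ref{sec:calculus} we define the calculus and express it in rank logic. We also describe its failure to find a refutation by means of \emph{strategies}.

In Section~\ref{sec:complete} we prove that the calculus is complete for Taylor templates (Theorem~\ref{thm:main}). We use one deep result as a black box, namely Zhuk's description of minimal unsatisfiable instances. It allows us to reduce the problem, by an induction of bounded depth, to the following situation. We have a simpler instance in which every value of every variable occurs in a solution, and we look for a solution that also satisfies some linear equations modulo~$p$. The difficulty is that the simpler instance may involve other primes as well as non-linear constraints. Reasoning over $\F_p$ then has no description of its solution set.

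Section~\ref{sec:pgroups} removes this difficulty, and it is the core of the paper. We use the solutions of the simpler instance as parameters to build a retraction that preserves the linear equations. If the retraction has minimal image, then the remaining domains carry transitive actions of $p$-groups. The instance thereby becomes a system of coset constraints over a $p$-group, and such systems have Nullstellensatz refutations of bounded degree.

Section~\ref{sec:applications} derives the equivalence above and the consequences for the polynomial calculus, for Frege systems and for cohomological consistency.

\subsection*{Related work}
Barto and Kozik~\cite{BK} showed that local consistency solves all templates that cannot simulate linear equations. Together with the lower bound of Atserias, Bulatov and Dawar~\cite{ABD}, this identifies the CSPs that are definable in $\FPC$. In our notation it is the case $\Pi(\TT)=\emptyset$. Rank logic~\cite{DGHL,GP} was introduced to overcome this barrier. It does not capture polynomial time~\cite{Lichter}, and to our knowledge it was open whether it defines all tractable CSPs, even for templates with a Mal'tsev polymorphism.

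Several relaxations were proposed as generic algorithms, among them BLP+AIP~\cite{BGWZ}, CLAP~\cite{CZ} and $\Z$-affine $k$-consistency~\cite{DO}. Lichter and Pago~\cite{LP} showed that each of these fails on a tractable template. They left open the case of \'O~Conghaile's cohomological $k$-consistency~\cite{OC}, which we settle positively. Zhuk~\cite{Zhuk25} proved that the singleton version of BLP+AIP solves all tractable templates with at most seven elements, and that it fails on a template derived from the dihedral group of order eight. Barto, Hadek and Zhuk~\cite{BHZ} solved that template with a higher level of a hierarchy modulo~$2$.

On the side of proof complexity, Atserias and Ochremiak~\cite{AO} showed that the standard reductions between CSPs preserve degree and size bounds. Their results and those of~\cite[Section~6.4]{GGPP} give the lower bound in our classification for the polynomial calculus. We supply the matching upper bound. Gaysin~\cite{Gaysin} studied Zhuk's algorithm in strong theories of bounded arithmetic. Dawar and Vagnozzi~\cite{DV} related the monomial calculus to linear-algebraic logics in the setting of graph isomorphism.

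Our argument builds on three earlier ideas. The first is Zhuk's structure theory~\cite{Zhuk20,Zhuk24}, so we do not obtain an independent proof of the dichotomy theorem. The second is localisation by idempotent polynomials, which comes from tame congruence theory~\cite{HM} and was used for CSPs by Mar\'oti and by Bulatov~\cite{Bulatov}. Lemma~\ref{lem:pgroup} is a variant of the analysis of E-minimal algebras in~\cite{HM}. The third is that products in a $p$-group are polynomials of bounded degree over $\F_p$, a fact familiar from the study of programs over groups~\cite{BST}.

\section{Preliminaries}\label{sec:prel}

\subsection{Templates and Polymorphisms}
A \emph{weak near-unanimity operation} (WNU) is an idempotent operation $w$ of arity $m\ge3$ that satisfies
\[
w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y).
\]
We write $x\circ y$ for this common value, and we call $w$ \emph{special} if $x\circ(x\circ y)=x\circ y$. If a prime $p$ divides $m-1$, then $\bZ_p$ denotes the algebra $(\F_p;\,y_1+\dots+y_m)$. It is idempotent, and its only subuniverse with more than one element is $\F_p$.

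Templates are finite and have finitely many relations. A template $\TT$ is a \emph{Taylor template} if its core has a WNU polymorphism. Let $\bT$ be the algebra of all idempotent polymorphisms of the core. A \emph{section} of $\bT$ is a quotient of a subalgebra that has at least two elements. A section is \emph{$q$-affine} if it is polynomially equivalent to a module whose additive group has prime exponent~$q$.

For a Taylor template let $\Pi(\TT)$ be the set of primes $q$ such that $\bT$ has a $q$-affine section. Clearly these primes are at most $|T|$. For any other template, $\bT$ has a two-element section on which all operations are projections~\cite{BJK,MM}, and we let $\Pi(\TT)$ be the set of all primes.

\begin{lem}\label{lem:wnu}
The core of a Taylor template $\TT$ has a special WNU polymorphism, of some arity $m$, such that every prime $p\le|T|$ that divides $m-1$ belongs to $\Pi(\TT)$.
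\end{lem}

\begin{proof}
We use the following result of Zhuk~\cite{Zhuk21}. If a finite idempotent algebra has no WNU term operation of arity $n\geq3$, then it has a section that is essentially unary, or $q$-affine for a prime $q$ dividing~$n$. Let $n$ be the product of an odd prime larger than $|T|$ and of all primes $q\le|T|$ outside $\Pi(\TT)$. Since $\bT$ has a WNU, it has no essentially unary section. Hence it has a WNU $w_1$ of arity $n$.

Put $w_{i+1}=w_1(w_i,\dots,w_i)$, with disjoint sets of variables. Then $w_i$ is a WNU of arity $n^i$, and its map $y\mapsto x\circ y$ is the $i$-th iterate of that of $w_1$. So $w_{|T|!}$ is special (cf.~\cite{MM}). A prime that divides $n^{|T|!}-1$ does not divide $n$.
\end{proof}

The choice of the arity only serves to get the optimal set of primes. If one is content with using all primes up to $|T|$, then any special WNU will do in what follows.

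\subsection{Instances}
Fix a finite set $A$ of values and a bound $r\geq1$ on arities. An \emph{instance} $I$ consists of a finite set $X$ of variables, non-empty \emph{domains} $D_x\subseteq A$, and a family of \emph{constraints}. A constraint $C$ has a \emph{scope} $V_C\subseteq X$ with $1\le|V_C|\le r$, and it is a subset of $\prod_{x\in V_C}D_x$. A \emph{partial assignment} is a map $s$ from a subset of $X$ to $A$, and its \emph{size} is $|s|=|\dom s|$. It \emph{violates} $I$ if $s(x)\notin D_x$ for some $x$, or if $V_C\subseteq\dom s$ and $s|_{V_C}\notin C$ for some $C$. A \emph{solution} is a total assignment that does not violate $I$. The solution set is \emph{subdirect} if for every $x$ and every $a\in D_x$ some solution maps $x$ to $a$.

An input of $\Hom(\TT)$ is an instance with $A=T$ in the obvious way. If $\bA=(A;w)$ is an algebra and all domains and constraints are closed under $w$, we speak of an instance \emph{over $\bA$}.

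A constraint $C$ is \emph{weaker} than $C'$ if $V_C\subseteq V_{C'}$ and $c|_{V_C}\in C$ for all $c\in C'$. We allow $C=C'$. A \emph{weakening} of $I$ has the same variables and domains as $I$, and each of its constraints is weaker than some constraint of~$I$.

\subsection{Monomials}
Fix a prime $p$. The \emph{monomial} $[s]\colon A^X\to\F_p$ has the value $1$ on the extensions of $s$ and the value $0$ elsewhere. Thus $[\emptyset]=1$. Let $\cF_k$ be the span of the monomials of size at most $k$. Let $\cV_k(I)\subseteq\cF_k$ be the span of those among them that violate $I$. Note that
\begin{equation}\label{eq:ideal}
\cV_k(I)\cdot\cF_l\subseteq\cV_{k+l}(I).
\end{equation}
The statement $1\in\cV_k(I)$ says that $I$ has a Nullstellensatz refutation of degree $k$ over $\F_p$.

\begin{lem}\label{lem:marginals}
A map $\mu$ from the partial assignments of size at most $k$ to $\F_p$ has the form $s\mapsto E[s]$, for a linear functional $E$ on $\cF_k$, if, and only if,
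\begin{equation}\label{eq:marginals}
\mu(s)=\sum_{a\in A}\mu(s\cup\{x\mapsto a\})\qquad\text{whenever } |s|<k \text{ and } x\notin\dom s .
\end{equation}
\end{lem}

\begin{proof}
The monomials themselves satisfy these equations. Conversely, fix $a_0\in A$. The monomials that avoid the value $a_0$ form a basis of $\cF_k$. Define $E$ to agree with $\mu$ on this basis. Then \eqref{eq:marginals} gives $E[s]=\mu(s)$ for all $s$, by induction on the number of occurrences of $a_0$ in~$s$.
\end{proof}

\subsection{Rank Logic}
For a set $\Pi$ of primes, $\FPR_\Pi$ extends $\FPC$ by operators for the rank of definable matrices over $\F_p$, for $p\in\Pi$. \emph{Rank logic} $\FPR$ is the case in which $\Pi$ is the set of all primes~\cite{DGHL}. Each formula uses only finitely many primes. We need that $\FPR_\Pi$ is closed under $\FPC$-interpretations, and that it can express the solvability of definable systems of linear equations over $\F_p$ for $p\in\Pi$.

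\section{The Monomial Calculus over Several Prime Fields}\label{sec:calculus}

We now define our proof system and show that it can be expressed in rank logic. After that we turn to the objects that witness the absence of a refutation. Throughout, $\Pi$ is a non-empty set of primes and $k\ge r$.

\subsection{The Calculus and Its Definability}

\begin{defi}
For an instance $I$, let $Z$ be the least set of partial assignments of size at most $k$ that is closed under the following rules.
\begin{itemize}
\item (Axiom) If $s$ violates $I$, then $s\in Z$.
\item (Multiplication) If $s\in Z$ and $s\subseteq t$, then $t\in Z$.
\item (Linear Combination) If, for some $p\in\Pi$, the monomial $[s]$ is an $\F_p$-linear combination of monomials $[t]$ with $t\in Z$, then $s\in Z$.
\end{itemize}
We say that $\monPC_k[\Pi]$ \emph{refutes} $I$ if $\emptyset\in Z$. It \emph{decides} $\Hom(\TT)$ if it refutes exactly the unsatisfiable instances of this problem.
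\end{defi}

The calculus is sound, because every monomial in $Z$ vanishes on every solution. To compare it with the usual algebraic systems, encode $I$ with Boolean variables $Y_{x,a}$. The axioms are $\sum_aY_{x,a}-1$, the products $Y_{x,a}Y_{x,b}$ for $a\ne b$, and the monomials of the minimal violating assignments. By Lemma~\ref{lem:marginals}, the linear relations between the functions $[s]$ are generated by monomial multiples of the first two kinds of axioms. Hence a refutation in $\monPC_k[\{p\}]$ is a refutation of degree $k+O(1)$ in the monomial calculus over $\F_p$ in the sense of~\cite{BG,GGPP}.

\begin{thm}\label{thm:definable}
For every template $\TT$, every $k$ and every finite $\Pi$, there is a sentence of $\FPR_\Pi$ which says that $\monPC_k[\Pi]$ refutes the input.
\end{thm}

\begin{proof}
Since $\TT$ and $k$ are fixed, the partial assignments of size at most $k$ are first-order interpretable in the input, and the first two rules are first-order definable. By Lemma~\ref{lem:marginals} and duality, the third rule applies to $s$ and $p$ if, and only if, a certain linear system over $\F_p$ is unsolvable. It consists of the equations \eqref{eq:marginals}, the equations $\mu(t)=0$ for $t\in Z$, and $\mu(s)=1$. This system is first-order definable from $Z$ and $s$. Hence $Z$ is an inflationary fixed point of a formula of $\FPR_\Pi$.
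\end{proof}

\subsection{Strategies}

\begin{defi}
A \emph{$k$-strategy} for $I$, with respect to $\Pi$, is a non-empty set $S$ of partial assignments of size at most $k$ with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item $S$ is closed under restrictions, and no member of $S$ violates $I$.
\item For all $s\in S$ and $p\in\Pi$ there is a linear functional $E\colon\cF_k\to\F_p$ such that $E[s]=1$, and $E[t]=0$ whenever $t\notin S$, or $t\ne s$ and $\dom t=\dom s$.
\end{enumerate}
We call $E$ a \emph{witness} for $s$.
\end{defi}

\begin{lem}\label{lem:dual}
If $\monPC_{2k}[\Pi]$ does not refute $I$, then $I$ has a $k$-strategy.
\end{lem}

\begin{proof}
Let $Z$ be the set derived in degree $2k$, and let $S$ consist of all $s\notin Z$ of size at most $k$. Then $\emptyset\in S$, and (S1) holds. For $s\in S$ and $p\in\Pi$ there is a functional $E'$ on $\cF_{2k}$ that vanishes on the monomials in $Z$ and has $E'[s]=1$. The functional $E(f)=E'(f\cdot[s])$ is a witness for $s$.
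\end{proof}

For a strategy $S$ let $S_x=\{a:\{x\mapsto a\}\in S\}$. Let $I|S$ be the instance obtained from $I$ by restricting each domain $D_x$ to $S_x$, and the constraints accordingly. For $a\in S_x$ let
\[
S^{x\mapsto a}=\{t: |t|\le k-1 \text{ and } t\cup\{x\mapsto a\}\in S\}.
\]
For an instance over $\bA=(A;w)$, we call $S$ \emph{closed} if $w(s_1,\dots,s_m)\in S$ for all $s_1,\dots,s_m\in S$ with the same domain. In that case $I|S$ is again an instance over $\bA$.

\begin{lem}\label{lem:strategies}
Let $S$ be a $k$-strategy for $I$, and let $w$ be idempotent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $s\in S$ and $\dom s\subseteq U$ with $|U|\le k$, then $s$ has an extension in $S$ with domain $U$.
\item $S$ is a $k$-strategy for $I|S$ and for every weakening of $I$.
\item If $k>r$ and $a\in S_x$, then $S^{x\mapsto a}\subseteq S$ is a $(k-1)$-strategy for $I$, in which $a$ is the only value of $x$. It is closed if $S$ is.
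\item If $I$ is an instance over $\bA$, then $I$ has a closed $k$-strategy.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The monomial $[s]$ is the sum of the monomials of its extensions to $U$. A witness for $s$ is non-zero on one of them.

(b) The first claim is clear. Let $C$ be weaker than a constraint $C'$ of $I$. By (a), every member of $S$ with domain $V_C$ extends to a member of $C'$, and so it lies in $C$.

(c) If $E$ is a witness for $t\cup\{x\mapsto a\}$, then $f\mapsto E(f\cdot[x\mapsto a])$ is a witness for $t$. Closure is preserved because $w(a,\dots,a)=a$.

(d) A union of $k$-strategies is a $k$-strategy, so we may assume that $S$ is the largest one. Let $S'$ be the set of all $w(s_1,\dots,s_m)$ with $s_i\in S$ on a common domain. It satisfies (S1). Let $E_i$ be a witness for $s_i$. For $f\in\cF_k$, the function $f\circ w$ on $(A^X)^m$ lies in $\cF_k^{\otimes m}$, so we can put $E(f)=(E_1\otimes\dots\otimes E_m)(f\circ w)$. Explicitly,
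\[
E[t]=\sum_{w(t_1,\dots,t_m)=t}E_1[t_1]\cdots E_m[t_m].
\]
This is a witness for $w(s_1,\dots,s_m)$ with respect to $S'$. Hence $S'$ is a $k$-strategy, and $S'\subseteq S$.
\end{proof}

\section{Completeness of the Monomial Calculus for Taylor Templates}\label{sec:complete}

In this section we prove our main theorem. Let $N\ge2$ be an upper bound on the number of values, and put
\[
k_0=(rN2^N)^N,\qquad \nu^*=(rN+1)(N^r+1),\qquad k^*=k_0+2\nu^*.
\]

\begin{thm}\label{thm:main}
Let $\TT$ be a Taylor template with at most $N$ elements and with relations of arity at most $r$. Let $\Pi\supseteq\Pi(\TT)$ be a non-empty set of primes. Then every instance of $\Hom(\TT)$ that has a $k^*$-strategy has a solution. In particular, $\monPC_{2k^*}[\Pi]$ decides $\Hom(\TT)$.
\end{thm}

The proof has two ingredients. The first is Zhuk's structure theorem, which we recall in Section~\ref{sec:zhuk}. The second is the following theorem, whose proof we postpone to Section~\ref{sec:pgroups}.

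\begin{thm}\label{thm:linear}
Let $\bA=(A;w)$ be an idempotent algebra with $|A|\le N$, where $w$ has arity $m\geq3$. Let $p\le N$ be a prime that divides $m-1$. Let $J$ be an instance over $\bA$ whose solution set is subdirect, and let a homomorphism $\chi_C\colon C\to\bZ_p$ be given for each constraint $C$ of $J$. Let $J_0$ be obtained from $J$ by replacing each $C$ with $\chi_C^{-1}(0)$. If $J_0$ has no solution, then $1\in\cV_{k_0}(J_0)$ over $\F_p$.
\end{thm}

For the rest of this section we fix $\bA=(A;w)$, where $|A|\le N$ and $w$ is a special WNU of arity $m$. We also fix a non-empty set $\Pi$ that contains every prime $p\le|A|$ dividing $m-1$.

\subsection{Unsatisfiable Instances and Hyperplanes}\label{sec:zhuk}
We use the terminology of~\cite{Zhuk20,Zhuk24}. A \emph{path} is a sequence $x_0,C_1,x_1,\dots,C_l,x_l$ with $x_{i-1},x_i\in V_{C_i}$. It \emph{connects} $a$ to $b$ if there are values $a=a_0,a_1,\dots,a_l=b$ and tuples $c_i\in C_i$ with $c_i(x_{i-1})=a_{i-1}$ and $c_i(x_i)=a_i$. An instance is \emph{$1$-consistent} if every constraint projects onto the domain of each of its variables. It is \emph{cycle-consistent} if, in addition, every path from a variable $x$ to itself connects each $a\in D_x$ to $a$.

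Let $J$ be a set of constraints, and let $\var(J)$ be the union of their scopes. Then $J$ is \emph{fragmented} if $\var(J)$ splits into two non-empty parts such that no scope meets both. It is \emph{linked} if, for each $x\in\var(J)$, any two elements of $D_x$ are connected by a path of $J$ from $x$ to $x$. An instance $I$ is \emph{irreducible} if every set of projections of constraints of $I$ that is neither fragmented nor linked has a subdirect solution set.

An \emph{expanded covering} of $I$ is an instance $I'$ over $\bA$, with constraints of any arity, together with a map $\pi$ from its variables to those of $I$ such that $D_y=D_{\pi(y)}$. Each constraint of $I'$ must be of one of two kinds. Either $\pi$ is injective on its scope and turns it into a constraint that is weaker than a constraint of $I$. Or $\pi$ is constant on its scope, and it contains all constant tuples.

For $x\in V_C$, let $\Con(C,x)$ be the set of pairs $(c(x),c'(x))$ for which $c,c'\in C$ agree outside $x$. Let $c[x\mapsto a]$ be the result of changing the value of $x$ in $c$ to $a$. The constraint $C$ is \emph{rectangular} if, for all $x\in V_C$, the conditions $c\in C$ and $(c(x),a)\in\Con(C,x)$ imply $c[x\mapsto a]\in C$. Finally, we call a congruence $\sigma$ on a domain $D$ \emph{perfect linear} if there are a prime $p$ dividing $m-1$ and a subuniverse $\zeta$ of $D\times D\times\bZ_p$ with the following two properties. The projection of $\zeta$ to $D\times D$ properly contains $\sigma$, and
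\begin{equation}\label{eq:zeta}
(a,a')\in\sigma\iff b=0\qquad\text{for all }(a,a',b)\in\zeta .
\end{equation}
(Zhuk's definition makes further requirements, which we do not need.)

\begin{thm}[Zhuk~\cite{Zhuk24}]\label{thm:zhuk}
Let $I$ be a cycle-consistent irreducible instance over $\bA$ that has no solution. Then $I$ has an expanded covering $\Upsilon$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item the solution set of $\Upsilon$ is not subdirect, and
\item every constraint $C$ of $\Upsilon$ is rectangular, and $\Con(C,x)$ is a perfect linear congruence on $D_x$ for every $x\in V_C$.
\end{enumerate}
\end{thm}

Let us indicate how this statement is read off from~\cite{Zhuk24}; the underlying arguments go back to~\cite{Zhuk20}. One weakens $I$ until it is \emph{crucial}, that is, until any further weakening of a constraint creates a solution. Weakenings and expanded coverings remain cycle-consistent and irreducible. The main inductive theorem of~\cite{Zhuk24}, applied to the trivial reduction of the domains, then offers two alternatives. In the first, the crucial instance has a subdirect solution set, which is impossible here. In the second, an expanded covering has a linked and \emph{connected} subinstance $\Upsilon$ whose solution set is not subdirect. Rectangularity is part of the definition of a connected instance. By Zhuk's lemma on connected instances, all congruences $\Con(C,x)$ of a cycle-consistent, linked and connected instance are perfect linear.

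We use the theorem in the following form. Call a constraint $C$ a \emph{hyperplane} if there are a subuniverse $C^+\supsetneq C$ of $\prod_{x\in V_C}D_x$, a prime $p_C\le|A|$ dividing $m-1$, and a homomorphism $\chi_C\colon C^+\to\bZ_{p_C}$ such that $C=\chi_C^{-1}(0)$.

\begin{cor}\label{cor:hyperplanes}
Let $I$ be a cycle-consistent irreducible instance over $\bA$ that has no solution. Then $I$ has a weakening $H$ over $\bA$ whose constraints are hyperplanes and whose solution set is not subdirect.
\end{cor}

\begin{proof}
Take $\Upsilon$ and $\pi$ from Theorem~\ref{thm:zhuk}, and let $H$ consist of the images under $\pi$ of the constraints of the first kind. If $s$ solves $H$, then $s\circ\pi$ solves $\Upsilon$. So the solution set of $H$ is not subdirect.

Let $C$ be a constraint of $H$, let $x\in V_C$, and let $\zeta$ and $p$ belong to $\sigma=\Con(C,x)$. Consider
\[
\xi=\{(c[x\mapsto a],b): c\in C,\ (c(x),a,b)\in\zeta\}.
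\]
This is a subuniverse. Let $C^+$ be its projection to the first component. Since $\sigma$ is reflexive, we have $C\subseteq C^+$. By rectangularity, $c[x\mapsto a]\in C$ holds if, and only if, $(c(x),a)\in\sigma$. So \eqref{eq:zeta} shows that $t\in C\iff b=0$ for all $(t,b)\in\xi$.

For $t\in C^+$, the set $\{b:(t,b)\in\xi\}$ is a subuniverse of $\bZ_p$, by idempotency. It cannot contain both $0$ and a non-zero element, so it is a singleton. Hence $\xi$ is the graph of a homomorphism $\chi\colon C^+\to\bZ_p$ with $\chi^{-1}(0)=C$.

Finally, choose $(a,a',b)\in\zeta$ with $b\ne0$. As $(a,a)\in\sigma$, some $c\in C$ has $c(x)=a$. The tuples of $C^+$ that agree with $c$ outside $x$ form a subuniverse with at most $|A|$ elements. Its image under $\chi$ contains $0$ and $b$, and so it is all of $\F_p$. Therefore $C^+\neq C$ and $p\le|A|$.
\end{proof}

\subsection{From Strategies to Solutions}
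The \emph{weight} of a constraint $C$ is
\[
\nu(C)=(N^r+1)\sum_{x\in V_C}|D_x|\;+\;\Bigl|\prod_{x\in V_C}D_x\setminus C\Bigr| .
\]
The weight of an instance is the largest weight of a constraint, or $0$ if there are no constraints. It is at most $\nu^*$. The second summand is at most $N^r$, which gives two simple facts.
\begin{enumerate}[label=(W\arabic*)]
\item If $C$ is weaker than $C'$, then $\nu(C)\le\nu(C')$. Moreover, $\nu(C^+)<\nu(C)$ for a hyperplane $C$.
\item Restricting the domains does not increase the weight of a constraint. It decreases the weight if some domain in the scope becomes smaller.
\end{enumerate}

\begin{lem}\label{lem:induction}
Every instance over $\bA$ of weight at most $j$ that has a $(k_0+2j)$-strategy has a solution.
\end{lem}

\begin{proof}
We use induction on $j$. For $j=0$ there are no constraints. Let $j\geq1$ and $k=k_0+2j$. The induction hypothesis has the following consequence.
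\begin{itemize}
\item[$(*)$] If $J$ is an instance over $\bA$ with a closed $(k-1)$-strategy $S'$, and $J|S'$ has weight less than $j$, then the solution set of $J|S'$ is subdirect.
\end{itemize}
Indeed, for $b\in S'_y$ we can apply the hypothesis to $J|S'$ restricted to the closed $(k-2)$-strategy $(S')^{y\mapsto b}$.

Now let $I$ have weight at most $j$, and let $S$ be a closed $k$-strategy for $I$. We replace $I$ by $I|S$, so that $D_x=S_x$ for all $x$.

\smallskip
\emph{Step 1: $I$ is cycle-consistent.} It is $1$-consistent by Lemma~\ref{lem:strategies}(a). We claim the following for every weakening of $I$.
\begin{itemize}
\item[$(**)$] If $\{x\mapsto a\}\cup\{y\mapsto b\}\in S$, then every path from $y$ to $x$ connects $b$ to $a$.
\end{itemize}
Walk along the path $y=x_0,C_1,\dots,x_l=x$, and maintain a value $a_i$ such that $\{x\mapsto a\}\cup\{x_i\mapsto a_i\}\in S$, starting with $a_0=b$. To make a step, extend this assignment to $x_{i+1}$ within $S$. Its restriction to $\{x_i,x_{i+1}\}$ extends within $S$ to the scope of $C_{i+1}$, and hence to a tuple of $C_{i+1}$. At the end we have $a_l=a$. The case $y=x$ and $b=a$ of $(**)$ is cycle-consistency.

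\smallskip
\emph{Step 2: $I$ is irreducible.} Let $J$ be a set of projections of constraints of $I$ that is neither fragmented nor linked. We regard it as a weakening of $I$. Call two pairs $(y,b)$ and $(y',b')$, with $y,y'\in\var(J)$, equivalent if a path of $J$ from $y$ to $y'$ connects $b$ to $b'$. Since $J$ is $1$-consistent and not fragmented, every class contains a pair $(y,b)$ for each $y\in\var(J)$. Since $J$ is not linked, there are at least two classes.

Fix $x\in\var(J)$ and $a\in D_x$, and put $S'=S^{x\mapsto a}$. By $(**)$, all pairs $(y,b)$ with $y\in\var(J)$ and $b\in S'_y$ are equivalent to $(x,a)$. Hence $S'_y\ne D_y$ for all $y\in\var(J)$. By (W1) and (W2), $J|S'$ has weight less than $j$. By $(*)$ it has a solution, and this solution maps $x$ to $a$. So the solution set of $J$ is subdirect.

\smallskip
\emph{Step 3: $I$ has a solution.} Otherwise, Corollary~\ref{cor:hyperplanes} yields a weakening $H$ that consists of hyperplanes, a variable $x$ and a value $a\in D_x$ such that no solution of $H$ maps $x$ to $a$. Put $S'=S^{x\mapsto a}$. This is a closed $(k-1)$-strategy for $H$. Let $H^+$ be obtained from $H$ by replacing each $C$ with $C^+$, and let $J=H^+|S'$. By (W1) and (W2), $J$ has weight less than $j$. By $(*)$, its solution set $R$ is subdirect.

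Consider the homomorphism
\[
\chi\colon R\to\prod_C\bZ_{p_C},\qquad s\mapsto\bigl(\chi_C(s|_{V_C})\bigr)_C ,
\]
where $C$ ranges over the constraints of $H$. An element of $\chi^{-1}(0)$ would be a solution of $H$ that maps $x$ to $a$. So $0\notin\chi(R)$.

Let $P$ be the product of the distinct primes $p_C$. It divides $m-1$. Substitute $y_1$ once, $y_2$ exactly $P-1$ times and $y_3$ exactly $m-P$ times into $w$. The resulting term acts as $y_1-y_2+y_3$ on every $\bZ_{p_C}$. So $\chi(R)$ is a coset of a subgroup of the abelian group $\prod_C\F_{p_C}$. This subgroup is the direct product of its Sylow subgroups. Consequently there is a single prime $p$ such that no $s\in R$ satisfies $\chi_C(s|_{V_C})=0$ for all $C$ with $p_C=p$.

We apply Theorem~\ref{thm:linear} to $J$ and $p$. We use the restrictions of the maps $\chi_C$ with $p_C=p$, and the zero homomorphism on all other constraints. The resulting instance $J_0$ has no solution, so $1\in\cV_{k_0}(J_0)$ over $\F_p$. On the other hand, $J_0$ is a weakening of $H|S'$, so no member of $S'$ violates it. Since $p\in\Pi$ and $k-1\geq k_0$, a witness for $\emptyset\in S'$ over $\F_p$ vanishes on $\cV_{k_0}(J_0)$ and maps $1$ to $1$. This is a contradiction.
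\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$ be the universe of the core of $\TT$, and let $w$ be given by Lemma~\ref{lem:wnu}. Then $\Pi$ contains every prime $p\le|A|$ that divides $m-1$. Let $h$ be a retraction of $\TT$ onto its core.

Suppose that an input of $\Hom(\TT)$ has a $k^*$-strategy $S$. Then $\{h\circ s:s\in S\}$ is a $k^*$-strategy for the same input over the core. Indeed, if $E$ is a witness for $s$, then $f\mapsto E(f\circ h)$ is a witness for $h\circ s$, where $h$ acts on assignments coordinatewise. This is an instance over $(A;w)$ of weight at most $\nu^*$, so it has a solution by Lemma~\ref{lem:induction}. The last assertion follows from Lemma~\ref{lem:dual} and soundness.
\end{proof}

\section{Linear Conditions on Solution Sets and Coset Constraints over $p$-Groups}\label{sec:pgroups}

It remains to prove Theorem~\ref{thm:linear}. We first show that coset constraints over a $p$-group have Nullstellensatz refutations of bounded degree. We then give a criterion for a group of permutations to be a $p$-group. Finally we construct the retraction that brings the two together. In this section all functions take values in $\F_p$.

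\subsection{Coset Constraints Have Refutations of Bounded Degree}

\begin{thm}\label{thm:cosets}
Let $G$ be a group of order $p^\ell$, and put $M=rp|G|$. Let $K$ be an instance in which every domain is $G$ and every constraint $C$ is a left coset of a subgroup $H_C\le G^{V_C}$. If $K$ has no solution, then $1\in\cV_{M^\ell}(K)$.
\end{thm}

\begin{proof}
We write $\cV_d$ for $\cV_d(K)$. Choose a central series $G=G_0>G_1>\dots>G_\ell=1$ with factors of order $p$, and let
\[
K_j=\{g\in G^X: g|_{V_C}\in C\cdot G_j^{V_C}\text{ for all }C\}.
\]
Then $K_0=G^X$, and $K_\ell$ is the solution set. We prove by induction on $j$ that, for every $d\ge1$, every $f\in\cF_d$ that vanishes on $K_j$ lies in $\cV_{dM^j}$. The theorem is the case $j=\ell$, $d=1$, $f=1$. For $j=0$ we have $f=0$.

Let $f\in\cF_d$ vanish on $K_{j+1}$. It suffices to find a function $f'$ such that
\begin{equation}\label{eq:goal}
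f'\text{ vanishes on }K_j\quad\text{and}\quad f-f'\in\cV_{dM}.
\end{equation}
For then $f'\in\cF_{dM}$, and we can apply the induction hypothesis to $f'$. If $K_j$ is empty, we take $f'=f$. So assume that $K_j\neq\emptyset$. Then $K_j$ is a left coset of the group
\[
L=\{h\in G^X:h|_{V_C}\in H_CG_j^{V_C}\text{ for all }C\}.
\]

Since $G_j/G_{j+1}$ is central in $G/G_{j+1}$, the subgroup $H_CG_{j+1}^{V_C}$ is normal in $H_CG_j^{V_C}$, and the quotient is an $\F_p$-vector space. Let $\bar\psi_C$ be the quotient map, and fix $u_C\in C$. Define $\psi_C$ on $G^{V_C}$ by $\psi_C(u_Ch)=\bar\psi_C(h)$ for $h\in H_CG_j^{V_C}$, and by $0$ elsewhere. The function $\psi_C$ vanishes on $C$. Collect the maps $\psi_C$ into one vector-valued function $\psi$ on $G^X$, and the maps $\bar\psi_C$ into one homomorphism $\bar\psi$ on $L$. Then the following hold:
\begin{itemize}
\item $\lambda\circ\psi\in\cV_r$ for every linear form $\lambda$;
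\item $\psi(gh)=\psi(g)+\bar\psi(h)$ for $g\in K_j$ and $h\in L$;
\item $K_{j+1}=\{g\in K_j:\psi(g)=0\}$.
\end{itemize}
In particular, $\psi(K_j)$ is an affine subspace.

If $0\notin\psi(K_j)$, then there is a linear form $\lambda$ with $\lambda\circ\psi=1$ on $K_j$. In this case $f'=f\cdot(1-\lambda\circ\psi)$ satisfies \eqref{eq:goal}, by \eqref{eq:ideal} and because $d+r\le dM$.

Otherwise $\psi(K_j)=\bar\psi(L)$. Choose $h_1,\dots,h_n\in L$ whose images under $\bar\psi$ form a basis of this space, and linear forms $\lambda_1,\dots,\lambda_n$ dual to this basis. Put $t_i=-\lambda_i\circ\psi\in\cV_r$. Reading the values of $t_i$ as integers in $\{0,\dots,p-1\}$, define
\[
\theta(g)=g\,h_1^{t_1(g)}\cdots h_n^{t_n(g)}\qquad(g\in G^X).
\]
For $g\in K_j$ we have $\theta(g)\in K_j$ and $\psi(\theta(g))=0$. So $f'=f\circ\theta$ vanishes on $K_j$.

It remains to bound the degree, independently of $n$. For $a\ne0$, the indicator function $[t_i=a]=1-(t_i-a)^{p-1}$ is a polynomial in $t_i$ without constant term. So it lies in $\cV_{r(p-1)}$. For a variable $x$, we compute in the group algebra $\F_p[G]$:
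\[
\theta(g)(x)=g(x)\prod_{i=1}^n\Bigl(1+\sum_{a=1}^{p-1}[t_i=a](g)\cdot\bigl(h_i(x)^a-1\bigr)\Bigr).
\]
The augmentation ideal of $\F_p[G]$ is nilpotent, because $G$ is a $p$-group. It has dimension $|G|-1$, so any product of $|G|$ of its elements is zero. When we expand the product above, only terms with fewer than $|G|$ indicator functions survive. Comparing the coefficients of $b\in G$ gives
\[
[x\mapsto b]\circ\theta\;\in\;[x\mapsto b]+\cV_{1+r(p-1)(|G|-1)}\;\subseteq\;[x\mapsto b]+\cV_M .
\]
A monomial of size at most $d$ is a product of at most $d$ functions $[x\mapsto b]$. Hence \eqref{eq:ideal} yields $f\circ\theta-f\in\cV_{dM}$, which proves \eqref{eq:goal}.
\end{proof}

\subsection{Operations with Slopes}
We consider pairs $(f,\alpha)$, where $f$ is an operation of some arity $l$ and $\alpha\in\F_p^l$. We call $\alpha$ the \emph{slope} of the pair. Pairs are composed by composing the operations, and by composing the slopes as linear forms. The $i$-th projection comes with the $i$-th unit vector as its slope. We usually denote a pair by its operation.

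\begin{lem}\label{lem:pgroup}
Let $U$ be a finite non-empty set, and let $\cQ$ be a set of operations on $U$ with slopes. Suppose that $\cQ$ is closed under composition and contains the projections, all constants with slope $0$, and a binary operation $*$ with slope $(1,1)$. Suppose further that every unary member of $\cQ$ with non-zero slope is a permutation. Then the unary members of slope $1$ form a $p$-group $\Gamma\le\Sym(U)$.
\end{lem}

\begin{proof}
Clearly $\Gamma$ is a group. The maps $y\mapsto y*z$ and $y\mapsto z*y$ are permutations for every $z$. Let $y/z$ and $z\backslash y$ be their $(p\cdot|U|!-1)$-th iterates. These are the inverse permutations. As binary operations they belong to $\cQ$, with slope $1$ in $y$ and slope $-1$ in $z$. Put
\[
d(y,z,u)=\bigl(y/(z\backslash z)\bigr)*(z\backslash u).
\]
Then $d\in\cQ$ has slope $(1,-1,1)$, and $d(y,z,z)=y$ and $d(z,z,u)=u$. So $d$ is a Mal'tsev operation.

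We first observe that \emph{a unary $f\in\cQ$ of slope $0$ has at most one fixed point}. Indeed, for any $u\in U$ the map $y\mapsto d(y,f(y),u)$ has slope $1$, so it is injective, and it sends every fixed point of $f$ to $u$.

We now use induction on $|U|$. Let $|U|>1$, and let $\beta$ be a minimal non-trivial congruence of the algebra $(U;\cQ)$. The hypotheses pass to $U/\beta$, so the image of $\Gamma$ in $\Sym(U/\beta)$ is a $p$-group. It suffices to prove that $g^p=1$ for every $g\in\Gamma$ that maps each $\beta$-class to itself.

\emph{Every unary $f\in\cQ$ of slope $0$ is constant on each $\beta$-class.} Suppose that $(a,b)\in\beta$ and $f(a)\ne f(b)$. The pairs $(h(f(a)),h(f(b)))$, for unary $h\in\cQ$, form a reflexive subuniverse of $U^2$. Because of the Mal'tsev operation, this is a congruence. It is non-trivial and contained in $\beta$, so it equals $\beta$. Hence some $h\circ f$ fixes both $a$ and $b$. This contradicts the first observation, since $h\circ f$ has slope $0$.

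\emph{If $g'\in\Gamma$ fixes $u$, then it fixes every $y$ in the $\beta$-class of $u$.} The map $y\mapsto d(g'(y),y,u)$ has slope $0$, so $d(g'(y),y,u)=d(u,u,u)=u=d(y,y,u)$. As $d$ is injective in its first argument, $g'(y)=y$.

Now let $g\in\Gamma$ map each class to itself. Let $u\in U$ and $v=g(u)$. For $z\in U$ let $T_z\in\Gamma$ be the map $y\mapsto d(y,u,z)$. Then $T_v^{-1}g$ fixes $u$, so $g$ and $T_v$ agree on the class of $u$. Therefore $g^p(u)=T_v^p(u)$. The map $z\mapsto T_z^p(u)$ belongs to $\cQ$ and has slope $p\cdot1=0$. Since $(u,v)\in\beta$ and $T_u$ is the identity, we get $T_v^p(u)=T_u^p(u)=u$. Thus $g^p=1$.
\end{proof}

\subsection{The Retraction}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $R$ be the solution set of $J$, and write $C_0=\chi_C^{-1}(0)$. If some $C_0$ is empty, then $1\in\cV_r(J_0)$. So we may assume that none is.

Let $\cP$ be the set of all pairs $(f,\alpha)$ of the following kind. The first component is a family $f=(f_x)_{x\in X}$ of operations $f_x\colon D_x^l\to D_x$, and $\alpha\in\F_p^l$. We require that, for every constraint $C$, the family $f$ maps $C^l$ into $C$ coordinatewise, and that there is a constant $\kappa_C\in\F_p$ with
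\[
\chi_C\bigl(f(c_1,\dots,c_l)\bigr)=\sum_{i=1}^l\alpha_i\,\chi_C(c_i)+\kappa_C\qquad\text{for all }c_1,\dots,c_l\in C .
\]
The set $\cP$ is closed under composition. It contains the projections, the operation $w$ with slope $(1,\dots,1)$, and every $s\in R$ as a constant with slope $0$.

\smallskip
\emph{A minimal retraction.} The unary members of $\cP$ with non-zero slope form a finite monoid. Among its idempotent elements choose $e$ such that $\sum_x|e_x(D_x)|$ is minimal, and put $U_x=e_x(D_x)$. The slope of $e$ is $1$. Applying $\chi_C$ to the equation $e(e(c))=e(c)$ shows that $\kappa_C=0$ for $e$. Hence
\begin{equation}\label{eq:e}
\chi_C(e(c))=\chi_C(c)\qquad\text{for all }c\in C .
\end{equation}
Let $\cP_U$ consist of the members of $\cP$ that map $U_x^l$ into $U_x$ for every $x$. \emph{Every unary $f\in\cP_U$ with non-zero slope permutes every $U_x$.} Otherwise an idempotent power of $f\circ e$ would contradict the minimality of $e$.

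The map $e$ sends solutions of $J$ to solutions. Fix $o\in e(R)$, and define
\[
y*z=e\bigl(w(y,z,o,\dots,o)\bigr).
\]
This is a member of $\cP_U$ with slope $(1,1)$. Write $o_C=o|_{V_C}$. Since $m\equiv1\pmod p$, equation \eqref{eq:e} gives
\begin{equation}\label{eq:star}
\chi_C(c'*c)=\chi_C(c')+\chi_C(c)-\chi_C(o_C)\qquad\text{for all }c,c'\in C .
\end{equation}

\smallskip
\emph{The groups.} Fix $x$, and let $\cQ_x$ be the set of the restrictions $f_x|_{U_x}$ for $f\in\cP_U$, with their slopes. Here we use that $R$ is subdirect. Every $a\in D_x$ equals $s(x)$ for some $s\in R$. If $a\in U_x$, then $e(s)$ is a constant in $\cP_U$ with value $a$ at $x$. So $\cQ_x$ contains all constants, and it satisfies the hypotheses of Lemma~\ref{lem:pgroup}. Its unary members of slope $1$ therefore form a $p$-group $\Gamma_x\le\Sym(U_x)$. For every $a\in D_x$, the map
\[
\gamma_x(a)\colon U_x\to U_x,\qquad y\mapsto y*a,
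\]
belongs to $\Gamma_x$, because it is the $x$-component of $y\mapsto y*s$.

Let $G$ be a Sylow $p$-subgroup of $\Sym(A)$. Each $\Gamma_x$ is isomorphic to a subgroup of $G$, and we identify it with such a subgroup. We put $\gamma_x(a)=1$ for $a\in A\setminus D_x$, and we let $\gamma$ act on partial assignments coordinatewise.

\smallskip
\emph{The coset instance.} For a constraint $C$, let $H_C\le\prod_{x\in V_C}\Gamma_x$ be the group generated by the elements $\gamma(c)$ for $c\in C$. It acts on $C\cap\prod_{x\in V_C}U_x$, and this set contains $o_C$. By \eqref{eq:star}, each generator changes the value of $\chi_C$ by a constant. So there is a group homomorphism $\tau_C\colon H_C\to\F_p$ with $\chi_C(h\cdot c')=\chi_C(c')+\tau_C(h)$ for all $h\in H_C$ and all $c'$ in this set. Put
\[
\widehat C=\{h\in H_C:\chi_C(h\cdot o_C)=0\}=\tau_C^{-1}\bigl(-\chi_C(o_C)\bigr).
\]
For $c\in C_0$, equation \eqref{eq:star} gives $\chi_C(\gamma(c)\cdot o_C)=\chi_C(o_C*c)=0$. Hence
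\begin{equation}\label{eq:into}
\gamma(C_0)\subseteq\widehat C .
\end{equation}
In particular $\widehat C$ is non-empty, so it is a coset of $\ker\tau_C$. Let $K$ be the instance over $G$ with the constraints $\widehat C$.

If $g$ were a solution of $K$, then we would obtain a solution of $J_0$ by mapping $x$ to $g(x)\cdot o(x)$ if $x$ occurs in a constraint, and to $o(x)$ otherwise. So $K$ has no solution. We have $|G|=p^\ell$ with $\ell\le(N-1)/(p-1)$, and therefore $|G|\le2^N$ and $(rp|G|)^\ell\le k_0$. By Theorem~\ref{thm:cosets}, $1\in\cV_{k_0}(K)$.

Finally, we compose this identity with $\gamma\colon A^X\to G^X$. If $t$ violates $K$, then $[t]\circ\gamma$ is the sum of the monomials $[s]$ with $\dom s=\dom t$ and $\gamma(s)=t$. By \eqref{eq:into}, each such $s$ violates $J_0$. Hence $1\in\cV_{k_0}(J_0)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Applications in Descriptive Complexity and Proof Complexity}\label{sec:applications}

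We now combine Theorem~\ref{thm:main} with known lower bounds and simulations.

\subsection{The Definability Dichotomy for Rank Logic}

\begin{thm}\label{thm:classification}
For every template $\TT$ and every finite non-empty set $\Pi$ of primes, the following are equivalent.
\begin{enumerate}
\item $\Pi(\TT)\subseteq\Pi$.
\item $\monPC_k[\Pi]$ decides $\Hom(\TT)$ for some $k$.
\item $\Hom(\TT)$ is definable in $\FPR_\Pi$.
\end{enumerate}
\end{thm}

\begin{proof}
If (1) holds, then $\Pi(\TT)$ is finite, so $\TT$ is a Taylor template and (2) follows from Theorem~\ref{thm:main}. By Theorem~\ref{thm:definable}, (2) implies (3).

For the remaining implication let $q\in\Pi(\TT)\setminus\Pi$. Let $\LIN(\F_q)$ be the solvability problem for linear systems over $\F_q$ with at most three variables per equation. We use two known results.
\begin{itemize}
\item If the relations of a template $\mathfrak B$ are subuniverses of powers of a section of $\bT$, then $\Hom(\mathfrak B)$ reduces to $\Hom(\TT)$ by an $\FPC$-interpretation~\cite{ABD}.
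\item The Cai--F\"urer--Immerman problem over $\F_q$ is not definable in $\FPR_\Pi$ when $q\notin\Pi$~\cite{DGP}. It reduces to $\LIN(\F_q)$ by an $\FPC$-interpretation (see~\cite[Section~6.4]{GGPP}).
\end{itemize}
If $\bT$ has a $q$-affine section, then the singletons and the relations $y_1-y_2+y_3-y_4=b$ are subuniverses of its powers. They express $\LIN(\F_q)$ with a few auxiliary variables per equation. Otherwise $\TT$ is not a Taylor template, and $\bT$ has a two-element section that preserves all Boolean relations. These express $\LIN(\F_q)$ as well, with $q$ Boolean variables for each unknown. In both cases $\Hom(\TT)$ is not definable in $\FPR_\Pi$.
\end{proof}

Since a formula uses only finitely many primes, we obtain an unconditional logical counterpart of the Bulatov--Zhuk theorem.

\begin{cor}
The problem $\Hom(\TT)$ is definable in rank logic if, and only if, $\TT$ is a Taylor template.
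\end{cor}

\subsection{The Polynomial Calculus in Positive Characteristic}
We use the encoding of Section~\ref{sec:calculus}.

\begin{thm}\label{thm:pc}
Let $\F$ be a field of characteristic $p>0$, and let $\TT$ be a template.
\begin{enumerate}
\item If $\Pi(\TT)\subseteq\{p\}$, then the unsatisfiable instances of $\Hom(\TT)$ have refutations of bounded degree in the polynomial calculus over $\F$, and even in the monomial calculus.
\item Otherwise there are unsatisfiable instances of size $O(n)$ whose refutations in the polynomial calculus over $\F$ require degree $\Omega(n)$.
\end{enumerate}
\end{thm}

\begin{proof}
The first part is Theorem~\ref{thm:main} for $\Pi=\{p\}$. The second part is known. For $q\in\Pi(\TT)\setminus\{p\}$, linear systems over $\F_q$ require linear degree over $\F$~\cite{BGIP}, and this bound transfers to $\Hom(\TT)$~\cite{AO}. See also~\cite[Section~6.4]{GGPP}.
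\end{proof}

In particular, over each field of positive characteristic, the monomial calculus and the full polynomial calculus solve the same CSPs in bounded degree.

\subsection{Frege Systems with Modular Counting Gates}
The standard CNF encoding of an instance has the variables $Y_{x,a}$. Its clauses say that each $x$ has exactly one value and that no constraint is violated.

\begin{cor}
Let $\TT$ be a Taylor template, and let $\Pi\supseteq\Pi(\TT)$ be finite and non-empty. Then the unsatisfiable instances of $\Hom(\TT)$ have polynomial-size refutations in a bounded-depth Frege system with gates $\mathrm{MOD}_p$ for $p\in\Pi$. In particular, they have polynomial-size Frege refutations.
\end{cor}

\begin{proof}
The set $Z$ derived by $\monPC_{2k^*}[\Pi]$ has polynomial size. We go through its members $s$ in the order of their derivation, and derive the clause $\bigvee_{x\in\dom s}\neg Y_{x,s(x)}$ for each of them. The first two rules amount to axioms and weakening. An application of the third rule is a Nullstellensatz derivation of constant degree over some $\F_p$, from the axioms and the earlier monomials. Such derivations can be simulated in polynomial size and constant depth with $\mathrm{MOD}_p$ gates~\cite{BIKPRS,Pitassi}. The last clause is empty.
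\end{proof}

\subsection{Cohomological Consistency}
The cohomological $k$-consistency algorithm~\cite{OC} computes the largest restriction-closed family $S$ of partial solutions of size at most $k$ with the following property. For each $s\in S$, the equations \eqref{eq:marginals} have an \emph{integer} solution $\mu$ that is supported on $S$, has $\mu(s)=1$, and vanishes on the other assignments with domain $\dom s$. The algorithm accepts if $S$ is non-empty.

\begin{cor}
Cohomological $k^*$-consistency decides $\Hom(\TT)$ for every Taylor template with at most $N$ elements and relations of arity at most $r$.
\end{cor}

\begin{proof}
Satisfiable instances are accepted. Conversely, suppose that $S$ is non-empty. Reducing the solutions $\mu$ modulo $p$ and using Lemma~\ref{lem:marginals}, we see that $S$ is a $k^*$-strategy with respect to the set of all primes. Now apply Theorem~\ref{thm:main}.
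\end{proof}

\section{Discussion: The Power of Linear Algebra for Constraint Satisfaction}

We have seen that local consistency and Gaussian elimination over prime fields, alternated until nothing changes, solve all tractable CSPs. The fields have to exchange nothing but excluded partial assignments. The polymorphism appears only in the correctness proof, and the same algorithm works for all Taylor templates of a given size and arity. For this class of problems, the correspondence between proof systems and logics of~\cite{GGPP} thus extends to finite fields: the monomial calculus and rank logic have the same power, for every finite set of characteristics.

Our bound on the degree is large, and we have not tried to optimise it. For templates of bounded width, a fixed level of local consistency is known to suffice once the level is at least the arity~\cite{Barto}. It would be interesting to know whether there is a similar collapse for cohomological consistency. That would give one polynomial-time algorithm for all Taylor templates of a given arity, even when the template is part of the input. Our proof does not yield this, since both the number of inductive steps and the degree in Theorem~\ref{thm:cosets} grow with the template.

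A second question concerns the black box. Theorem~\ref{thm:zhuk} is needed here only for instances that have strategies of high degree, which is a much stronger assumption than cycle-consistency and irreducibility. A direct argument under this assumption would give a new proof of the dichotomy theorem. Finally, our results concern fixed templates. They leave open whether linear-algebraic logics can simulate the full polynomial calculus over a finite field on arbitrary inputs, as Dawar and Vagnozzi~\cite{DV} conjecture for graph isomorphism.

\begin{thebibliography}{99}\small

\bibitem{ABD} A.~Atserias, A.~Bulatov, and A.~Dawar. Affine systems of equations and counting infinitary logic. \emph{Theoret. Comput. Sci.}, 410:1666--1683, 2009.

\bibitem{AO} A.~Atserias and J.~Ochremiak. Proof complexity meets algebra. \emph{ACM Trans. Comput. Log.}, 20(1), 2019.

\bibitem{BST} D.~A.~M. Barrington, H.~Straubing, and D.~Th\'erien. Non-uniform automata over groups. \emph{Inform. and Comput.}, 89:109--132, 1990.

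\bibitem{Barto} L.~Barto. The collapse of the bounded width hierarchy. \emph{J. Logic Comput.}, 26:923--943, 2016.

\bibitem{BHZ} L.~Barto, M.~Hadek, and D.~Zhuk. Toward a uniform algorithm and uniform reduction for constraint problems. Preprint, 2026.

\bibitem{BK} L.~Barto and M.~Kozik. Constraint satisfaction problems solvable by local consistency methods. \emph{J. ACM}, 61(1), 2014.

\bibitem{BG} C.~Berkholz and M.~Grohe. Limitations of algebraic approaches to graph isomorphism testing. In \emph{ICALP}, 2015.

\bibitem{BGWZ} J.~Brakensiek, V.~Guruswami, M.~Wrochna, and S.~\v{Z}ivn\'y. The power of the combined basic linear programming and affine relaxation for promise constraint satisfaction problems. \emph{SIAM J. Comput.}, 49:1232--1248, 2020.

\bibitem{Bulatov} A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In \emph{FOCS}, 2017.

\bibitem{BJK} A.~Bulatov, P.~Jeavons, and A.~Krokhin. Classifying the complexity of constraints using finite algebras. \emph{SIAM J. Comput.}, 34:720--742, 2005.

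\bibitem{BGIP} S.~Buss, D.~Grigoriev, R.~Impagliazzo, and T.~Pitassi. Linear gaps between degrees for the polynomial calculus modulo distinct primes. \emph{J. Comput. System Sci.}, 62:267--289, 2001.

\bibitem{BIKPRS} S.~Buss, R.~Impagliazzo, J.~Kraj\'{\i}\v{c}ek, P.~Pudl\'ak, A.~Razborov, and J.~Sgall. Proof complexity in algebraic systems and bounded depth Frege systems with modular counting. \emph{Comput. Complexity}, 6:256--298, 1996/97.

\bibitem{CZ} L.~Ciardo and S.~\v{Z}ivn\'y. CLAP: A new algorithm for promise CSPs. \emph{SIAM J. Comput.}, 52:1--37, 2023.

\bibitem{DO} V.~Dalmau and J.~Opr\v{s}al. Local consistency as a reduction between constraint satisfaction problems. In \emph{LICS}, 2024.

\bibitem{DGP} A.~Dawar, E.~Gr\"adel, and W.~Pakusa. Approximations of isomorphism and logics with linear-algebraic operators. In \emph{ICALP}, 2019.

\bibitem{DGHL} A.~Dawar, M.~Grohe, B.~Holm, and B.~Laubner. Logics with rank operators. In \emph{LICS}, 2009.

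\bibitem{DV} A.~Dawar and D.~Vagnozzi. On the relative power of algebraic approximations of graph isomorphism. arXiv:2103.16294, 2021.

\bibitem{Gaysin} A.~Gaysin. Proof complexity of CSP. Preprint, 2022.

\bibitem{GGPP} E.~Gr\"adel, M.~Grohe, B.~Pago, and W.~Pakusa. A finite-model-theoretic view on propositional proof complexity. \emph{Log. Methods Comput. Sci.}, 15(1), 2019. Corrected version 2022, arXiv:1802.09377.

\bibitem{GP} E.~Gr\"adel and W.~Pakusa. Rank logic is dead, long live rank logic! \emph{J. Symb. Log.}, 84(1), 2019.

\bibitem{HM} D.~Hobby and R.~McKenzie. \emph{The Structure of Finite Algebras}. Contemporary Mathematics 76, AMS, 1988.

\bibitem{Lichter} M.~Lichter. Separating rank logic from polynomial time. \emph{J. ACM}, 70(2), 2023.

\bibitem{LP} M.~Lichter and B.~Pago. Limitations of affine integer relaxations for solving constraint satisfaction problems. In \emph{ICALP}, 2025.

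\bibitem{MM} M.~Mar\'oti and R.~McKenzie. Existence theorems for weakly symmetric operations. \emph{Algebra Universalis}, 59:463--489, 2008.

\bibitem{OC} A.~\'O~Conghaile. Cohomology in constraint satisfaction and structure isomorphism. In \emph{MFCS}, 2022.

\bibitem{Pitassi} T.~Pitassi. Algebraic propositional proof systems. In \emph{Descriptive Complexity and Finite Models}, DIMACS Series 31, AMS, 1997.

\bibitem{Zhuk20} D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM}, 67(5), 2020.

\bibitem{Zhuk21} D.~Zhuk. Strong subalgebras and the constraint satisfaction problem. \emph{J. Mult.-Valued Logic Soft Comput.}, 36:455--504, 2021.

\bibitem{Zhuk24} D.~Zhuk. A simplified proof of the CSP dichotomy conjecture and XY-symmetric operations. arXiv:2404.01080, 2024.

\bibitem{Zhuk25} D.~Zhuk. Singleton algorithms for the constraint satisfaction problem. Preprint, 2025.

\end{thebibliography}

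\end{document}
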